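\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\rmd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bN}{\bar N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
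\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\bz}{\boldsymbol z}

\title[Linear kinetic equations in power-law scalings]{Linear Landau and non-cutoff Boltzmann equations from Newtonian dynamics in power-law scaling regimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a three-dimensional gas at equilibrium, with a truncated Riesz potential of exponent $s\ge1$, range $\eps$ and strength $\eps^\alpha$, and with the activity prescribed by kinetic theory. For small $\alpha>0$ we prove that the empirical measure of the trajectories converges to the law of the linear Landau process in the Coulomb case $s=1$, and of the linear Boltzmann process without angular cutoff for $s>1$. The dynamics is deterministic, all particles interact, and the number of collisions per particle grows as a power of $1/\eps$. The proof compares the true trajectories, in relative entropy, with those of a random dynamics.
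\end{abstract}
\maketitle

\section{Introduction}

Which kinetic equation describes a gas depends on the balance between its density and the range and strength of its interaction. In the Boltzmann--Grad limit a particle has a bounded number of collisions per unit time. The Landau equation and the Boltzmann equation without cutoff instead describe the effect of a diverging number of collisions, almost all of them weak.

Rossi, Simonella and Vuoksenmaa \cite{RSV} organize these regimes by two exponents. The Hamiltonian and the activity are
\begin{equation}\label{eq:H}
\sum_i\frac{|v_i|^2}2+\sum_{i<j}\eps^\alpha\varphi\Big(\frac{x_i-x_j}\eps\Big),\qquad \mu_\eps=\eps^{-3-\delta}.
\end{equation}
They bound the cumulants of chaotic states below a critical line in the $(\alpha,\delta)$ plane. In the same plane they draw the \emph{kinetic lines}, on which a kinetic equation is conjectured to hold \cite{NVW}. For truncated Riesz potentials with $s\ge1$ the kinetic line is $\delta=2\alpha/s-1$, with a logarithmic correction at $s=1$. Their results are static. Here we study the dynamics on these lines.

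The obstacle is that, for any $\alpha>0$, a particle collides about $\eps^{-2\alpha/s}$ times per unit time. Its past then involves the whole gas, and expansions in collision trees, which go back to Lanford \cite{Lanford}, do not reach that far. For a tagged hard sphere at equilibrium, the linear Boltzmann equation was derived for all fixed times in \cite{BLLS}, and for collision rates $o(\sqrt{\log\log N})$ in \cite{BGSR}; see also \cite{Fougeres}. The long-time theorems for the nonlinear equation \cite{DHM,DJW,OpenAI} concern the Boltzmann--Grad scaling or very slow departures from it.

The closest results to ours are those of Catapano \cite{Catapano} on the linear Landau equation, of Ayi \cite{Ayi} on the linear Boltzmann equation without cutoff, and of Le Bihan \cite{LeBihan}, who derives the linearized versions of both equations for truncated Riesz potentials. In these works the effective number of collisions diverges more slowly than any power of $1/\eps$. Power-law regimes have been treated for backgrounds without self-interaction, such as the Lorentz gas \cite{DP,DR} or a free gas \cite{BLB}.

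Our main result, Theorem \ref{thm:main}, derives the linear kinetic equations for the interacting gas on an initial segment $0<\alpha<\alpha_0$ of each of these kinetic lines. It is a law of large numbers for the trajectories. It follows from Theorem \ref{thm:quant}, which shows that the linear Boltzmann approximation of a dilute gas of soft particles is valid for a number of mean free times that is a negative power of the volume fraction.

The proof does not expand the dynamics. We describe a trajectory by its positions at discrete times. Then a collision with a nondegenerate cross-section looks like a collision of points, whose action is convex whatever the potential. This allows us to shadow the true trajectory by a trajectory of a random dynamics. The Jacobian of the shadowing map cancels the determinant in the Liouville measure, and the two laws turn out to be close in relative entropy. Multiple and degenerate collisions have no convexity. We cut them out and pay for them in entropy. It follows that the outgoing direction of a typical collision can be resampled at a scale much larger than the range of the interaction. An approximate martingale, built from an annihilation process, turns this into the Markov property. Apart from the entropy bound, all estimates concern the Gibbs measure over a short time interval.

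Several ingredients are classical: shadowing as a route to stochastic stability \cite{Kifer}, Hill's determinant formula \cite{BT}, the convexity of point billiards \cite{FKM}, Marton's coupling \cite{Marton}, and the tree description of ballistic annihilation \cite{MT}.

Section \ref{sec2} states the results and discusses the scalings. Section \ref{sec3} proves them, assuming the resampling property, Proposition \ref{prop:fresh}. Section \ref{sec4} proves that proposition.

\section{Set-up and main results}\label{sec2}

Fix $s\ge1$ and let $\varphi(x)=\Phi(|x|)$, where
\begin{equation}\label{eq:Phi}
\Phi(r)=r^{-s}-1-s(1-r)\quad(r\le1),\qquad \Phi(r)=0\quad(r\ge1).
\end{equation}
This is the Riesz potential, truncated so that the force is continuous. The particles $z_i=(x_i,v_i)\in\T^3\times\R^3$ move according to the Hamiltonian \eqref{eq:H}. Initially they have the grand canonical Gibbs distribution with activity $\mu_\eps$ and temperature one. In the language of \cite{RSV}, this is the maximally chaotic state with one-particle density $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

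\begin{assumption}[Kinetic line]\label{ass}
Let $\alpha>0$, $\kappa=\eps^\alpha$ and $\mu_\eps=\eps^{-2}L$, where
\[
L=\kappa^{-2/s}\quad\text{if }s>1,\qquad L=\big(\kappa^2\log(1/\kappa)\big)^{-1}\quad\text{if }s=1 .
\]
\end{assumption}

\begin{definition}[Limit process]
Write $w=v-v_*$. For $s=1$ let $\cL$ be the linear Landau operator
\[
\cL\phi=M^{-1}\nabla\cdot(MA\nabla\phi),\qquad A(v)=2\pi\int\frac{|w|^2I-w\otimes w}{|w|^3}\,M(v_*)\rmd v_* .
\]
For $s>1$ let $\cL$ be the linear Boltzmann operator without cutoff,
\[
\cL\phi(v)=\int M(v_*)\,|w|\int_{w^\perp}\big[\phi(v+\Delta_\infty)-\phi(v)\big]\rmd b\rmd v_* .
\]
Here $\Delta_\infty$ is the change of velocity in a collision with impact parameter $b$ for the \emph{untruncated} potential $|x|^{-s}$, and the direction of $b$ is integrated first. We denote by $(x^\infty,v^\infty)$ the process with generator $v\cdot\nabla_x+\cL$ and initial law $M(v)\rmd x\rmd v$.
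\end{definition}

Uniqueness for this martingale problem is checked in Subsection \ref{sec:limit}. For $t>0$ and $t_1,\dots,t_m\in[0,t]$, an \emph{observable} is a function $F(z)=F(x|_{[0,t]},v(t_1),\dots,v(t_m))$ of one trajectory. Paths $x$ carry the uniform distance.

\begin{theorem}[Kinetic limit]\label{thm:main}
For every $s\ge1$ there is $\alpha_0>0$ such that, under Assumption \ref{ass} with $0<\alpha<\alpha_0$, every bounded continuous observable satisfies
\[
\lim_{\eps\to0}\E\,\Big|\frac1{\mu_\eps}\sum_iF(z_i)-\E F(x^\infty,v^\infty)\Big|=0 .
\]
\end{theorem}

Taking $F(z)=\phi_0(z(0))\phi(z(t))$ gives a statement out of equilibrium.

\begin{corollary}\label{cor}
Let $\phi_0,\phi\in C_b(\T^3\times\R^3)$. Under the same hypotheses,
\[
\frac1{\mu_\eps}\sum_i\phi_0(z_i(0))\,\phi(z_i(t))\longrightarrow\int\phi\,f(t)\rmd x\rmd v\qquad\text{in }L^1,
\]
where $f$ is the solution of
\[
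\partial_tf+v\cdot\nabla_xf=M\cL(f/M),\qquad f(0)=\phi_0M,
\]
given by the limit process. In particular, the law of a tagged particle with initial density $\phi_0M$ converges to $f(t)$.
\end{corollary}

\begin{remark}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item There is no noise in the dynamics and no averaging over the potential. The only randomness is in the initial state.
\item Strong collisions occur at distance $\eps^{1+\alpha/s}$. The potential is thus truncated at $\eps^{-\alpha/s}$ core radii, a polynomial cutoff as in \cite{DP}.
\item The threshold $\alpha_0$ is small, and we do not compute it. The background is at equilibrium. We do not derive the nonlinear equations.
\end{enumerate}
\end{remark}

\subsection{Comments on the scaling regimes}
For $s>1$, Assumption \ref{ass} reads $\delta=2\alpha/s-1$, the kinetic line of \cite{RSV}. For $s=1$ it reads $\delta=2\alpha-1$, corrected by the Coulomb logarithm. The endpoint $\alpha=0$ is the Boltzmann--Grad scaling.

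In all cases $L$ is the order of the number of collisions per unit time, and $\eta=\eps L=\mu_\eps\eps^3$ is the order of the volume fraction. The proof uses that all but a polynomially small fraction of the collisions deflect by much more than $\eta$. This fails for potentials with an untruncated tail, which we do not treat.

\subsection{Quantitative estimate}
Multiply lengths and times by $L$. The torus now has side $L$, the potential is $\kappa\Phi(|x|/\eta)$ and the activity is $\eta^{-2}$. Put $\bN=\eta^{-2}L^3$. From now on $\eta,\kappa,L$ are independent parameters.

Suppose two particles reach relative position $\eta\omega$, $|\omega|=1$, with relative velocity $w$, where $w\cdot\omega<0$. Let $\Delta(w,\omega)$ be the resulting change of velocity of the first one. The \emph{Boltzmann process} $\hat z=(\hat x,\hat v)$ starts from $L^{-3}M\rmd x\rmd v$, moves freely, and jumps by $\Delta(\hat v-v_*,\omega)$ with intensity
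\begin{equation}\label{eq:rate}
((\hat v-v_*)\cdot\omega)_-\,M(v_*)\rmd\omega\rmd v_*\rmd t .
\end{equation}
Its jump rate $\nu(v)=\pi\int|v-v_*|M(v_*)\rmd v_*$ satisfies $0<\nu_0\le\nu(v)\le C(1+|v|)$.

\begin{theorem}[Polynomially many collisions]\label{thm:quant}
For every $s\ge1$ there is $c>0$ with the following property. Let $\eta$ be small, $\eta^c\le\kappa\le1$ and $1\le L\le1/\eta$. Let $F$ be a $1$-Lipschitz observable on $[0,\eta^{-c}]$ with $|F|\le1$, depending on $m$ velocities. Then
\[
\E\,\Big|\frac1{\bN}\sum_iF(z_i)-\E F(\hat z)\Big|\le(1+m)\,\eta^c .
\]
\end{theorem}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:quant}}\label{sec3}

Constants $c,C>0$ depend only on $s$. We fix small numbers $a,b>0$ and set
\begin{gather*}
\tau=\eta^a,\qquad h=\tau^{3/4},\qquad T=b\log(1/\tau),\qquad K=e^{\nu_0T/2},\\
V=\log(1/\eta),\qquad \ell=\eta^{1/4},\qquad n=(K+T)/\tau .
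\end{gather*}
We round so that $h$ is a multiple of $\tau$ and $K,T$ are multiples of $h$, and we assume $\kappa\ge\tau$. The number $a$ is so small that every quantity $\eta^c\tau^{-C}$ below is less than $\tau^{10}$. The number $b$ is so small that every quantity $e^{CT}$ is less than $\tau^{-1/100}$. Powers of $V$, $T$ and $K$ are absorbed in $e^{CT}$ when convenient. \emph{Step} $k$ is the interval $[k\tau,(k+1)\tau]$, and a \emph{window} is an interval $[jh,(j+1)h]$.

\subsection{Equilibrium estimates}
A \emph{contact} is a maximal time interval during which two given particles are within distance $\eta$. Let $\fJ$ be the measure
\[
\tfrac12\eta^{-2}((v-v_*)\cdot\omega)_+M(v)M(v_*)\rmd t\rmd x\rmd\omega\rmd v\rmd v_*
\]
on pairs which end a contact at time $t$ and positions $x\pm\eta\omega/2$. Its mass $\fJ_\tau$ in one step is $C\tau\bN$. It is invariant under rotation of a pair about its centre of mass.

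We use the following comparison theorem \cite{GK}: \emph{a finite point process whose Papangelou intensity with respect to a measure $m$ is at most one can be realized as a subset of a Poisson process of intensity $m$.}

Since $\Phi\ge0$, the Gibbs configuration $\cZ_t$ at any time is therefore contained in a Poisson process of intensity $\eta^{-2}M$. The Georgii--Nguyen--Zessin (GNZ) formula shows that the expected number of missing points is at most $C\eta\bN$. By stationarity and the flux formula, at most $\fJ_\tau$ contacts begin in a step, on average. Likewise, at most $CV\tau$ particles on average enter a given ball of radius $\le2\eta$ that moves with speed $\le CV$ during a step.

The expected sum of the moduli of the forces is at most
\[
C\bN\int_{\R^3}\kappa|\Phi'(|x|)|e^{-\kappa\Phi(|x|)}\rmd x\le C\bN .
\]
Integrate the time derivative of $\sum_ie^{|v_i|^2/4}$ in absolute value, term by term. This shows that, outside an event of probability $\eta^{100}$, there are at most $2\bN$ particles and all speeds are at most $V$ on $[0,n\tau]$. This event contributes negligibly to all expectations below.

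A two-body collision is \emph{nondegenerate} if the incoming and outgoing speeds are at most $V$, the relative speed $u$ is at least $\tau^2$, and the impact parameter $\beta$, in units of $\eta$, lies in $[\tau^2,1-\tau^2]$.

\begin{lemma}[Two-body problem]\label{lem:two}
Consider a nondegenerate collision that begins in $[\tau^2,\tau-\tau^2]$. Let $(y_0,w_0)$ and $(y_0',w_0')$ be the relative states at times $0$ and $\tau$. On a ball of radius $\tau^C$ around $(y_0,y_0')$ there are functions $\mathsf w,\mathsf w'$ such that $\mathsf w(y_0,y_0')=w_0$, the relative motion leads from $(y,\mathsf w)$ to $(y',\mathsf w')$, and
\begin{equation}\label{eq:pinned}
\mathsf w=-\frac{|y|+|y'|}\tau\frac y{|y|}+\eta f_1,\quad
\mathsf w'=\frac{|y|+|y'|}\tau\frac{y'}{|y'|}+\eta f_2,\quad
\Big|\det\frac{\partial\mathsf w}{\partial y'}\Big|=\eta^2e^{f_3},
\end{equation}
with $\|f_j\|_{C^2}\le\tau^{-C}$. Moreover, $\Delta$ is $\tau^{-C}$-Lipschitz near nondegenerate data, and the time-$\tau$ flow is $\eta^{-2}$-Lipschitz on the $\eta^2$-neighbourhood of the initial state.
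\end{lemma}

\begin{proof}
We first adapt a computation from \cite[Chapter 8]{GST}. Put $g=4\kappa/u^2$. Define $r=r(\beta,\psi)\in[\beta,1]$ and $G\ge\beta$ by
\[
\beta^2/r^2+g\Phi(r)=\sin^2\psi,\qquad G=\beta/r-gr^2\Phi'(r)/(2\beta).
\]
The classical integrals for the deflection angle and the duration become
\[
\theta=\pi-2\arcsin\beta-2\int_{\arcsin\beta}^{\pi/2}\frac{\sin\psi}G\rmd\psi,
\qquad \frac{2\eta}{u\beta}\int_{\arcsin\beta}^{\pi/2}\frac{r^2\sin\psi}G\rmd\psi .
\]
Hence $\theta$ and the duration divided by $\eta$ have derivatives of any fixed order bounded by $\tau^{-C}$. We have $\partial_\beta r=1/G$ and $r\Phi''+2\Phi'\ge2s$, so
\[
\partial_\beta G=-\frac{(G-\beta/r)^2}{\beta G}-\frac{gr(r\Phi''+2\Phi')}{2\beta G}\le-\tau^C .
\]
Since $G=\beta$ at the lower endpoint, $\partial_\beta\theta=2\int G^{-2}\partial_\beta G\sin\psi\rmd\psi\le-\tau^C$. This also holds on $[\tau^2/2,1-\tau^2/2]$, and $0\le\theta\le\pi$. Therefore $\sin\theta\ge\tau^C$.

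For given $y$, parametrize the motion by the entry point $\eta\omega$ and the speed $u$. Then $w=ue$ with $e=(\eta\omega-y)/|\eta\omega-y|$, and
\begin{equation}\label{eq:dw}
\mathrm dw=\eta^2u^2|e\cdot\omega|\,|\eta\omega-y|^{-2}\rmd\omega\rmd u .
\end{equation}
The final position is a smooth function of $(y,\omega,u,\eta)$ up to $\eta=0$, with derivatives bounded by $\tau^{-C}$. At $\eta=0$ it equals $(\tau u-|y|)e'$, where $e'$ is the outgoing direction. Its Jacobian in $(\omega,u)$ is then
\[
\tau|y'|^2\,|e\cdot\omega|\,\beta^{-1}|\partial_\beta\theta|\sin\theta\ge\tau^C .
\]
The implicit function theorem gives $(\omega,u)$ as a function of $(y,y',\eta)$, with derivatives bounded by $\tau^{-C}$. Taylor's formula in $\eta$ and \eqref{eq:dw} give \eqref{eq:pinned}. The Lipschitz bounds follow from the bounds on the derivatives.
\end{proof}

\subsection{Regular particles and resampling}
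Fix a step. The \emph{free line} of a particle is the free motion issued from its state at the beginning of the step. We call a set of one or two particles \emph{separated} if, during the step, they have no contact with other particles and their free lines stay at distance greater than $(1+\tau)\eta$ from the other free lines. A separated particle is \emph{free}. A separated pair that performs a collision as in Lemma \ref{lem:two} is an \emph{isolated pair}. We write $\cS$ for the set of free particles and $\cC$ for the set of isolated pairs.

A \emph{cluster} is a connected component of the graph of contacts in a window. It is \emph{simple} if it has at most three particles and at most two contacts. A particle is \emph{regular} in a step if it is free or in an isolated pair, and its cluster in the window containing the step is simple.

\begin{lemma}\label{lem:count}
In each step, $\E|\cC|\ge\fJ_\tau-CV\tau^2\bN$, and the expected number of non-regular particles is at most $CV\tau^2\bN$.
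\end{lemma}

\begin{proof}
By the GNZ formula, $\E|\cC|$ is the integral, over collisions as in Lemma \ref{lem:two}, of the probability that an independent Gibbs gas leaves the pair separated. These collisions have measure at least $\fJ_\tau-C\tau^2\bN$. The probability is at least $1-CV\tau$, by the flux bound. This proves the first claim.

The expected number of contacts meeting the step is at most $\fJ_\tau+C\eta\bN$. The expected number of pairs of free lines that come within $(1+\tau)\eta$ is at most $(1+C\tau)\fJ_\tau+C\eta\bN$. Subtracting the isolated pairs from both counts bounds the number of particles outside $\cS$ and $\cC$.

For clusters we use the standard bound of \cite{BGSS}. A cluster of $m$ particles evolves autonomously. Select a spanning forest of its initial contacts, then the contacts that merge two components, in time order. An initial contact confines a relative position to a volume $C\eta^3$. A merging in $\mathrm dt$ confines the relative translation of two components to a volume $CV\eta^2\rmd t$. There are $m^{m-2}$ labelled trees. So the expected number of particles in clusters of size $m$ is at most $(CVh)^{m-1}\bN$, and the sum over $m\ge4$ is less than $\tau^2\bN$.

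Two particles alone cannot have a second contact in a window. Consider three particles. Discarding a set of measure $\eta^c\bN$, we may assume the following. There is no initial contact. Particles $1,2$ collide and leave with velocities $v_1,v_2$, where $|v_1-v_2|\ge\eta^{1/8}$. After a time at least $\eta^{1/8}$, particles $2,3$ collide. Both collisions last at most $\eta^{1/2}$. For the last condition, note that the integral of the duration against the flux is the static measure of pairs in contact.

A third contact must be between particle $1$ and a particle leaving the second collision, say with velocity $v'$. Then $v'-v_1$ and $v_2-v_1$ are antiparallel up to an angle $CV\eta^{1/4}$. So $v_1$ lies within $CV^2\eta^{1/4}$ of the segment $[v_2,v']$. Parametrize by the outgoing data of the first collision and the incoming data of particle $3$. Then $v'$ does not depend on $v_1$, and integration in $v_1$ bounds the measure by $\eta^c\bN$.
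\end{proof}

Let $\lambda_0$ be the normalized Haar measure on $\{R\in SO(3):|R-I|\le\ell\}$. Let $\lambda$ be the law of $R'R^{-1}$ for independent $R,R'\sim\lambda_0$. Under $\lambda$, the image of a unit vector is within $2\ell$ of it and has density at most $C\ell^{-2}$. To \emph{rotate a pair} is to apply a rotation to its relative position and relative velocity. We write $R\cC$ for the particles of $\cC$ at the end of the step, after each pair has been rotated.

\begin{proposition}[Resampling of collisions]\label{prop:fresh}
For each $k<n$ one can construct two equilibrium trajectories $\bz,\bz'$ of the gas, and rotations for the isolated pairs of $\bz'$ in step $k$, which given $\bz'$ are independent with law $\lambda$. Outside an event of probability $\eta^{10}$ they have these properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item The two trajectories have the same initial positions, and the same regular particles and regular pairs in every step $j\le k$. At both ends of such a step, the velocities of a regular particle agree within $\eta^{1/5}$.
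\item There is a set $\cE_k$, containing the particles that are not regular in step $k$, outside which the states at time $(k+1)\tau$ in $\bz$ and in the rotated $\bz'$ agree within $\eta^{11/10}$.
\end{enumerate}
Moreover $\sum_k\E|\cE_k|\le e^{CT}\tau^{9/8}n\bN$.
\end{proposition}

\subsection{The annihilation model}
Proposition \ref{prop:fresh} says that the fine details of a trajectory after its next collision cannot be predicted. We now build the corresponding predictor. Fix a time $t=k\tau$.

A \emph{line} is a free trajectory with a birth time. Two lines \emph{meet} when their distance decreases to $\eta$. In the \emph{annihilation process}, two living lines that meet are both removed. In addition, a line of velocity $v$ is removed by an independent \emph{clock}, with mark $(v_*,\omega)$ and intensity
\begin{equation}\label{eq:clock}
((v-v_*)\cdot\omega)_-\,M(v_*)\big(1-e^{-\nu(v_*)(u-t)_+}\big)\rmd\omega\rmd v_*\rmd u
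\end{equation}
at time $u$. We call these the clocks \emph{started at $t$}. They stand for particles that will have collided after time $t$.

Partition $\R^3$ into cubes of side $\tau$, with a uniformly random origin. Expectations include the average over this origin. The \emph{outcome} of a line is the step in which it is removed, together with the cube containing the corresponding $\Delta(v-v_*,\omega)$. For a configuration $\cY$ at time $t$ and $z\in\cY$, let $p_t(z;\cY)$ be the law of the outcome of $z$. Let $\cK_t(v)$ be the law of the outcome of the first jump of the Boltzmann process started at time $t$ with velocity $v$.

We write $\|\cdot\|$ for the $\ell^1$ norm on the outcomes before time $t+2T$ whose cube meets $\{|\Delta|\le2V\}$. There are at most $\tau^{-5}$ of them. In the variable $w$, the intensity \eqref{eq:rate} depends on $v$ only through $M(v-w)$. Hence
\begin{equation}\label{eq:Klip}
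\|\cK_t(v)-\cK_t(v')\|\le CVT|v-v'|\qquad(|v|,|v'|\le2V).
\end{equation}

An \emph{ambient configuration} is a union $\cX\cup\cJ$ of two independent Poisson processes: $\cX$ consists of lines at time $t$, with intensity $\eta^{-2}M$, and $\cJ$ of pairs of lines born in the step, with intensity $\fJ$. Independent rotations of the pairs do not change its law.

The \emph{dependency set} $D(z)$ consists of the lines reached from $z$ by a chain of meetings at decreasing times in $[t,t+2T]$, ignoring removals. These lines and their clocks determine the outcome of $z$ up to time $t+2T$. Put $D^*(z)=\{z':z\in D(z')\}$. In an ambient configuration with an added point, for a line $z$ of this point and $p\le18$,
\begin{equation}\label{eq:moments}
\E|D(z)|^p+\E|D^*(z)|^p\le e^{CT}(1+\text{speeds of the added point})^p .
\end{equation}
To see this, explore the set in time, adding all lines of a Poisson point as soon as one of them meets a line already found. A line of velocity $v$ adds points at rate at most $C(1+|v|)$, and their velocities have uniform Gaussian tails. So the sum $S$ of $1+|v|$ over the lines found satisfies $\frac{\mathrm d}{\mathrm du}\E S^p\le C\E S^p$.

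We also use the \emph{tube estimate}. Suppose a line is at distance $r\ge4\eta$ from a given line at a given time, and both speeds are at most $CV$. It can come within $2\eta$ of that line only if its velocity lies within $CV\eta/r$ of a fixed straight line in $\R^3$. On the torus we apply this to each of the at most $(CVT)^3$ relevant periodic images.

\begin{lemma}[Stability]\label{lem:stab}
Let $\cY,\cY'$ be random configurations at time $t$ or $t+\tau$, each contained in some ambient configuration. Suppose their lines are partially matched, matched states are within $\eta^{11/10}$, and the expected number of unmatched lines is at most $\gamma\bN$. Then, with clocks started at the same time, the laws of the outcomes satisfy
\[
\E\sum_{\text{\rm matched }z,z'}\|p(z;\cY)-p(z';\cY')\|\le e^{CT}(\gamma+\tau^2)^{17/18}\bN .
\]
\end{lemma}

\begin{proof}
For any random subset $\cE$ of an ambient configuration, H\"older's inequality, the Mecke formula and \eqref{eq:moments} give
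\begin{equation}\label{eq:holder}
\E\#\{z:D(z)\cap\cE\ne\emptyset\}\le\E\sum_{z\in\cE}|D^*(z)|\le e^{CT}(\E|\cE|)^{17/18}\bN^{1/18}.
\end{equation}
Couple the clocks of matched lines. They can be made equal up to time $t+2T$, except with probability $\eta^c$. Call a line \emph{exceptional} if one of the following holds.
\begin{itemize}[leftmargin=*]
\item It is unmatched, its clock differs from that of its match, or its speed exceeds $V$.
\item It is initially within $2\eta$ of another line, or it meets its sibling or both lines of a pair.
\item One of its meetings or its clock mark is degenerate, or it misses another line by less than $\tau^2\eta$.
\item Two among its meeting times, its clock time and the multiples of $\tau$ are within $\tau^4$.
\item One of its values of $\Delta$ is within $\tau^4$ of the boundary of a cube.
\end{itemize}
By the Mecke formula, the tube estimate and the random origin of the cubes, the expected number of exceptional lines is at most $(\gamma+e^{CT}\tau^2)\bN$.

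By Lemma \ref{lem:two}, a meeting of two non-exceptional lines persists for their matches, and its time and its $\Delta$ change by at most $\eta^{1/10}\tau^{-C}\ll\tau^4$. Suppose neither $D(z)$ nor $D(z')$ contains an exceptional line. Then, by induction along the chains, the two sets have the same meetings in the same order on each line. The outcomes therefore agree, and \eqref{eq:holder} concludes the proof.
\end{proof}

Now rotate the pairs of $\cJ$ independently according to $\lambda$, and write $\E_R$ for the average over these rotations only. Let $q(z)$ be the law of the outcome of $z$ in the annihilation process of $\cX\cup R\cJ$, with clocks started at $t+\tau$.

\begin{lemma}[Self-averaging]\label{lem:self}
We have
\begin{align}
\E\sum_{z\in\cX}\|\E_Rq(z)-p_t(z;\cX)\|&\le\tau^{2}\bN,\label{eq:self1}\\
\E\sum_{z\text{ \rm a line of }\cJ}\|\E_Rq(Rz)-\cK_{t+\tau}(v)\|&\le e^{CT}\tau^2\bN.\label{eq:self2}
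\end{align}
Moreover, let $g_z$ be a function of the outcomes counted in $\|\cdot\|$, bounded by one and depending only on $z=(x,v)$. Then
\begin{equation}\label{eq:self3}
\E\,\Big|\sum_{z\in\cX}\langle g_z,p_t(z;\cX)\rangle-\eta^{-2}\!\int\langle g_z,\cK_t(v)\rangle M\rmd z\Big|\le\tau^2\bN .
\end{equation}
\end{lemma}

\begin{proof}
Take $t=0$. Give each pair two independent rotations, so that it carries two lines of type $1$ and two of type $2$. Lines of $\cX$ have type $0$. Let $q^{j}$ be computed with the types $0$ and $j$. Meetings between types $1$ and $2$ play no role. By the Mecke formula, we may add one or two root points and explore their dependency sets.

\emph{Step 1: Comparison with a tree.} In the \emph{ideal tree}, each node is a line with a deadline. Its children form an independent Poisson sample of the lines that meet it before the deadline, and the deadline of a child is the time of that meeting. The bound \eqref{eq:moments} holds for this tree as well.

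Reveal the sampled points one at a time, each with all its lines. The true exploration can be coupled with the ideal one as long as no new line meets a revealed line, or a periodic image of one, except in the meeting by which it was sampled. We also stop if a speed exceeds $V$ or two revealed velocities are within $\eta^{1/2}$.

We claim that, for a node $z_1$ and a revealed line or image $z_2$, the points sampled at $z_1$ that conflict with $z_2$ have intensity at most $\eta^c$.

The sampled line meets $z_1$ at some time $u$, and its velocity has density at most $CV^C$. If $z_2\neq z_1$, the tube estimate bounds its contribution by
\[
CV^C\int_0^{2T}\min\big\{1,\eta/|x_1(u)-x_2(u)|\big\}\rmd u\le\eta^{1/3}.
\]
Indeed, either $|v_1-v_2|\ge\eta^{1/2}$, or $z_2$ is an image of $z_1$ at distance at least one.

Now consider the other lines of a sampled pair. Outside intensity $\eta^c$, the relative speed of the pair is at least $\eta^{1/20}$, and it is born at least $\eta^{1/40}$ before $u$. Integrating over the velocity of the sampled line, we may also assume that it is born at distance at least $\eta^{1/20}$ from $z_2$. The velocity of the sibling has density at most $CV$, so the tube estimate applies to it. A line of the other type has its velocity on a sphere, with angular density at most $C\ell^{-2}$. The tube meets this sphere within two caps of angular radius $\eta^{0.44}$, which have probability at most $C\eta^{0.38}$. The same bounds apply to the images of the point's own lines and to the condition on the velocities. This proves the claim.

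By \eqref{eq:moments}, at most $\eta^{-c/3}$ lines are revealed, except with probability $\eta^{c/3}e^{CT}$. So the coupling fails with probability at most $\eta^{c}\tau^{-C}$, for a new $c$.

\emph{Step 2: The ideal tree.} Consider the types $0$ and $j$. The children of a node that are alive when they meet it, together with its clock, form a Poisson process. Its intensity is \eqref{eq:rate} with $M$ replaced by a function $f$, where
\begin{gather*}
\frac{f(u,v)}{M(v)}=S(0,u,v)+\nu(v)\int_0^{u\wedge\tau}\!\!S(u',u,v)\rmd u'+1-e^{-\nu(v)(u-\tau)_+},\\
S(u',u,v)=\exp\Big(-\pi\int_{u'}^u\!\int|v-v_*|f(u'',v_*)\rmd v_*\rmd u''\Big).
\end{gather*}
The function $f=M$ is a solution. It is the only one, by Gronwall's lemma for $\int(1+|v|)|f-M|\rmd v$. Thus the outcome of a root born at time $u'$ has law $\cK_{u'}(v)$. The same argument applies to type $0$ alone, with clocks started at $0$.

The living lines of type $j$ have density $M(e^{-\nu(u-\tau)_+}-e^{-\nu u})$. Adding the clocks started at $\tau$ gives $M(1-e^{-\nu u})$, which is the density in \eqref{eq:clock} for clocks started at $0$. Let $\mathcal T_0$ be the set of nodes joined to a root of type $0$ through type $0$ only. It follows that $\E[q^j\,|\,\mathcal T_0]=p_0$, and that $q^1,q^2$ are independent given $\mathcal T_0$.

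\emph{Step 3: Second moments.} In the true configuration,
\[
\E\|\E_Rq-p_0\|_{\ell^2}^2=\E\langle q^1-p_0,q^2-p_0\rangle .
\]
The right side vanishes in the ideal tree, so it is at most $\eta^c\tau^{-C}$. There are at most $\tau^{-5}$ outcomes, and \eqref{eq:self1} follows.

For \eqref{eq:self2}, take the two rotated versions of $z$ as roots. Their ideal trees are independent. By \eqref{eq:Klip}, $\E_Rq(Rz)$ is therefore within $\eta^c\tau^{-C}$ of $\cK_{u'}(v)$ in mean. Replacing the birth time $u'$ by $\tau$ costs $CVT\tau$, and $\cJ$ has $C\tau\bN$ lines on average.

For \eqref{eq:self3}, compute the first two moments with one and two independent roots of type $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quant}}\

\emph{Step 1: Records.} The \emph{record} of a trajectory consists of its initial position, the cube of its initial velocity, and the outcomes of its successive collisions. Let $\bar v$ be the sum of the centres of the recorded cubes. A \emph{flight} starts at time $0$ or at the end of a step containing a collision.

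The record is \emph{aborted} if a flight lasts longer than $T$, if $|\bar v|>V$, or if it has more than $\tau^{-1/2}$ collisions. Otherwise it is \emph{complete} when the next flight would start at or after time $K$. A particle of the gas is \emph{dropped} if it has a non-regular step before its record ends. The Boltzmann process is dropped if it jumps twice in a step. During a flight $|v-\bar v|\le C\tau^{1/2}$.

Consider the Markov chain on records in which a flight starting at time $t$ has outcome law $\cK_t(\bar v)$. The Boltzmann process has $O(K)$ flights on average. By \eqref{eq:Klip}, its record can be coupled with the chain so that they are equal and complete, except with probability
\begin{equation}\label{eq:chain}
e^{CT}\tau^{1/2}+CKe^{-\nu_0T}\le\eta^{c'} .
\end{equation}
From here on $c'>0$ may depend on $a$ and $b$.

Let $\bar F$ be a function of complete records with $|\bar F|\le1$. Extend it by zero to aborted records and dropped particles. Let $J(\mathsf r)$ be the expectation of $\bar F$ for the chain started from the record $\mathsf r$, and let $\bar m$ be the unconditional expectation.

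We define the \emph{value} of particle $i$ at time $t=k\tau$, when its record is $\mathsf r_i$. It is $0$ if the particle has been dropped, and $J(\mathsf r_i)$ if the record has ended. Otherwise it is
\[
\langle g_i,p_t(z_i;\cZ_t)\rangle,\qquad g_i(o)=J(\mathsf r_i\text{ followed by }o).
\]
Let $\cU_k$ be the sum of the values. Then $\cU_n=\sum_i\bar F(\mathsf r_i)$. By Lemma \ref{lem:stab}, \eqref{eq:self3} and \eqref{eq:Klip},
\begin{equation}\label{eq:U0}
\E|\cU_0/\bN-\bar m|\le e^{CT}\tau^{1/2}.
\end{equation}

\emph{Step 2: Resampling.} Let $\widetilde\cU$ be defined like $\cU_{k+1}$, with the same records, but with $\cZ_{t+\tau}$ replaced by $\cS\cup R\cC$. Here the rotations are independent with law $\lambda$.

We first place this configuration in an ambient one. Let $\cW$ be $\cZ_t$ without its isolated pairs. It determines $\cS$. Given $\cW$, the set $\cC$ is a Poisson process of collisions as in Lemma \ref{lem:two}, conditioned on all pairs being separated. By Liouville's theorem its Papangelou intensity with respect to $\fJ$ is at most one. So we can take $\cC\subset\cJ$ with $\cJ$ independent of $\cW$, and $\E|\cJ\setminus\cC|\le CV\tau^2\bN$ by Lemma \ref{lem:count}.

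Draw another set $\cC^\circ$ of pairs from the same conditional law, independently. Then $\cZ^\circ=\cW\cup\cC^\circ$ is a Gibbs configuration independent of $\cJ$. Embed it in a Poisson process $\cX$ independent of $\cJ$. Then $\cS\cup R\cC\subset\cX\cup R\cJ$.

Now use the coupling of Proposition \ref{prop:fresh}. By (a) and the random origin of the cubes, the records in $\bz$ and $\bz'$ up to time $t+\tau$ agree, except for an expected fraction $Cn\eta^{1/5}/\tau$ of the particles. By (b), Lemma \ref{lem:stab} and Jensen's inequality,
\begin{equation}\label{eq:step2}
\sum_k\E|\cU_{k+1}(\bz)-\widetilde\cU(\bz')|\le e^{CT}\tau^{17/16}n\bN .
\end{equation}

\emph{Step 3: The average over rotations.} Consider three annihilation processes during the step:
\begin{itemize}[leftmargin=*]
\item that of $\cZ_t$, with clocks started at $t$;
\item that of $\cX$, with clocks started at $t$;
\item that of $\cX\cup R\cJ$, with clocks started at $t+\tau$.
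\end{itemize}
Free particles survive and isolated pairs annihilate, unless a clock rings or there is a meeting with a line of $\cX\setminus\cZ^\circ$ or $R\cJ$. A clock rings during the step with probability at most $C(1+|v|)\tau^2$. The expected number of meetings in the step that involve $R\cJ$ is at most $C\tau^2\bN$. By \eqref{eq:holder}, at most $\eta^c\bN$ lines on average meet $\cX\setminus\cZ^\circ$.

By Lemma \ref{lem:count}, the sets of survivors at time $t+\tau$ therefore differ from $\cS$, $\cS$ and $\cS\cup R\cC$, respectively, by at most $e^{CT}\tau^2\bN$ lines on average. Apply Lemma \ref{lem:stab} at time $t+\tau$, and then \eqref{eq:self1} and \eqref{eq:self2}. This gives
\begin{align}
\E\sum_{z\in\cS}\|\E_Rp_{t+\tau}(z;\cS\cup R\cC)-p_t(z;\cZ_t)\|&\le e^{CT}\tau^{3/2}\bN,\label{eq:one}\\
\E\sum_{z\text{ a line of }\cC}\|\E_Rp_{t+\tau}(Rz;\cS\cup R\cC)-\cK_{t+\tau}(v)\|&\le e^{CT}\tau^{3/2}\bN .\label{eq:two}
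\end{align}
These are bounds in norm, so they apply to test functions that depend on the whole trajectory.

For a free regular particle, \eqref{eq:one} compares the new value with the old one. For a particle in a regular pair, the old value is $J$ of its new record up to $CV\tau^2$, because the annihilation process predicts its collision exactly unless a clock rings. The average of its new value is also close to $J$ of the new record, by \eqref{eq:two}, \eqref{eq:Klip} and the definition of $J$. The error from \eqref{eq:Klip} is $e^{CT}\tau^{1/2}$ for each of $C\tau\bN$ particles. Hence
\begin{equation}\label{eq:step3}
\E|\E_R\widetilde\cU-\cU_k|\le e^{CT}\tau^{3/2}\bN .
\end{equation}

Removing $R\cC$ changes $\widetilde\cU$ by at most $C\sum_{z\in R\cJ}|D^*(z)|$, and the result does not depend on the rotations. By Cauchy--Schwarz, \eqref{eq:moments} and the concentration of $|\cJ|$,
\begin{equation}\label{eq:var}
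\E|\widetilde\cU-\E_R\widetilde\cU|^2\le e^{CT}\tau^2\bN^2 .
\end{equation}

\emph{Step 4: Conclusion.} Let $\chi(x)=\sqrt{1+(x-\bar m)^2}-1$, so that $|\chi'|,|\chi''|\le1$. Use \eqref{eq:step2}, expand $\chi$ to second order around $\E_R\widetilde\cU/\bN$, and use \eqref{eq:step3} and \eqref{eq:var}. Summing over $k$ gives
\[
\E\chi(\cU_n/\bN)\le\E\chi(\cU_0/\bN)+e^{CT}n\tau^{17/16}.
\]
Since $n\tau\le2K$, the last term is at most $\tau^{1/20}$. With \eqref{eq:U0} we obtain
\begin{equation}\label{eq:LLN}
\E\,\Big|\frac1{\bN}\sum_i\bar F(\mathsf r_i)-\bar m\Big|\le\eta^{c'} .
\end{equation}

The choice $\bar F=1$ and \eqref{eq:chain} show that all but an expected fraction $C\eta^{c'}$ of the particles have complete records. A complete record determines the position on $[0,K]$ within $\tau^{1/3}$. It determines $v(t_j)$ within $C\tau^{1/2}$, unless there is a collision in the step containing $t_j$, which has probability $O(\tau)$. Let $\bar F$ be $F$ evaluated on the path reconstructed from the record. Then \eqref{eq:LLN} and \eqref{eq:chain} prove the theorem, since $K$ is a fixed negative power of $\eta$. \qed

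\subsection{Proof of Theorem \ref{thm:main}}\label{sec:limit}
Under Assumption \ref{ass}, $L\le\eps^{-2\alpha}$ and $\eta\le\eps^{1-2\alpha}$. If $2\alpha<c(1-2\alpha)$, Theorem \ref{thm:quant} covers any fixed macroscopic time. It suffices to treat Lipschitz observables. So it remains to prove that the Boltzmann process, accelerated by $L$, converges to the limit process. This is a grazing collision limit of a familiar kind; compare \cite{DP,LBW}.

Write $u=|w|$ and $g=4\kappa/u^2$. Averaging over the direction of the impact parameter gives $\Delta$ the mean $-(1-\cos\theta)w/2$, and $|\Delta|\le u\theta/2$. Integrating the force along a nearly straight trajectory gives
\[
\theta\le C\min\{1,g\beta^{-s}\}.
\]

For $s>1$ put $\beta=\kappa^{1/s}|b|$. The rescaled force is bounded by the Riesz force and converges to it locally uniformly, so $\Delta\to\Delta_\infty$. Also $\int\theta^2\rmd b\le Cu^{-4/s}$ by the bound on $\theta$. Since $u^{2-4/s}$ is locally integrable, the generators converge on $C_c^\infty$ by dominated convergence.

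For $s=1$ we have $\theta=(1+o(1))g/\beta$ when $g\ll\beta\ll1$. Therefore
\[
Lu\int_0^1\theta^2\,2\pi\beta\rmd\beta\to32\pi u^{-3},\qquad Lu\int_0^1\theta^3\beta\rmd\beta\to0,
\]
and both are bounded by $Cu^{-3}(1+|\log u|)$. The drift converges to $-8\pi\int w|w|^{-3}M(v_*)\rmd v_*$, which equals $\nabla\cdot A-Av$, and the covariance converges to $2A$. So the generators again converge to $\cL$.

In both cases the convergence is locally uniform, and the drift and covariance have uniform polynomial bounds in $v$. Stationarity and Aldous's criterion give tightness. Every limit point is stationary and solves the martingale problem.

It remains to check uniqueness. For $s=1$, the matrix $A$ is smooth and positive definite, and the equation has locally Lipschitz coefficients. For $s>1$ we use a Tanaka-type estimate, as in \cite{FG}. Parametrize the jumps by $v_*$, by $\zeta=|w||b|^2$, and by a uniform unit vector $\omega$ whose projection on $w^\perp$ gives the direction of $b$. Their intensity then does not depend on $v$. The deflection angle is $\vartheta(|b||w|^{2/s})$, where $\vartheta(x)+x|\vartheta'(x)|\le C\min\{1,x^{-s}\}$. With $\gamma=1-4/s>-3$, this gives
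\begin{multline*}
\iint|\Delta_\infty(w,\zeta,\omega)-\Delta_\infty(\tilde w,\zeta,\omega)|^2\rmd\zeta\rmd\omega\\
\le C|w-\tilde w|^2\big(|w|^\gamma+|\tilde w|^\gamma\big)\Big(1+\log_+\frac{|w|}{|w-\tilde w|}\Big).
\end{multline*}
The logarithm comes from $\omega$ nearly parallel to $w$. The drift is a multiple of $(|w|^\gamma w)*M$, which is smooth. Integrating in $v_*$ and applying Osgood's lemma gives pathwise uniqueness for the stochastic equation. This implies uniqueness for the martingale problem \cite{Kurtz}. \qed

\section{Proof of Proposition \ref{prop:fresh}: Entropy comparison}\label{sec4}

We perturb the true trajectory by much less than $\eta$, without changing its collisions, so that it becomes a typical trajectory of a random dynamics. The section has five parts.
\begin{enumerate}
\item Subsection \ref{s41} removes the non-regular steps.
\item Subsection \ref{s42} proves that the remaining boundary value problem is coercive, and computes its Jacobian.
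\item Subsection \ref{s43} constructs the perturbed trajectory.
\item Subsection \ref{s44} bounds its entropy relative to the random dynamics.
\item Subsection \ref{s45} builds the coupling.
\end{enumerate}
Throughout we condition on having at most $2\bN$ particles, with speeds at most $V$.

\subsection{Cutting out the non-regular steps}\label{s41}
The \emph{pattern} of a trajectory lists the regular particles and the regular pairs of each step. A \emph{strand} is a maximal run of regular steps of one particle. Its \emph{nodes} are the pairs $(k,i)$ of a grid time in the run and the particle. The first and last are \emph{boundary} nodes, and the others are \emph{interior} nodes. Let $N_b$ be the number of strands that start at a positive time. By Lemma \ref{lem:count},
\begin{equation}\label{eq:Nb}
\E N_b\le CV\tau^2n\bN .
\end{equation}

For a fixed pattern, the \emph{cut dynamics} takes the initial state of every strand as input. It applies free flight or the two-body flow in each step, as the pattern prescribes. The true trajectory is a solution, but its inputs at positive times are functions of the initial configuration $Z_0$. To give them a density, add to each of these $N_b$ inputs an independent vector, uniform in $[-\sigma_1,\sigma_1]^6$, where
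\[
\sigma_1=\eta^{10+5(K+T)/h}.
\]
A regular particle lies in a simple cluster, which has at most two collisions in its window. By Lemma \ref{lem:two}, errors grow by a factor at most $\eta^{-5}$ per window. The resulting solution is therefore within $\eta^9$ of the true trajectory. Let $X$ denote its positions at the nodes.

For each pattern, $Z_0$ and the perturbed inputs have, on their support, the joint density
\begin{equation}\label{eq:input}
\mathsf G(Z_0)\,(2\sigma_1)^{-6N_b},
\end{equation}
where $\mathsf G$ is the Gibbs density. Nothing else about the non-regular steps will be used.

\subsection{The boundary value problem}\label{s42}
In each regular step, the initial and final velocities are functions of the initial and final positions. For a free particle, or a centre of mass, both equal the displacement divided by $\tau$. For the relative motion of a pair they are given by Lemma \ref{lem:two}. At an interior node $(k,i)$, let $E_{k,i}$ be the initial velocity in step $k$ minus the final velocity in step $k-1$. Then $E(X)=0$. Let $H$ be minus the derivative of $E$ with respect to the interior positions.

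\begin{lemma}\label{lem:coer}
At all node positions within $\tau^C$ of $X$ in the supremum norm, $\langle\xi,H\xi\rangle\ge\tau^4|\xi|^2$ for every $\xi$.
\end{lemma}

\begin{proof}
By \eqref{eq:pinned}, $H=H_0+O(\eta\tau^{-C})$ in operator norm, where $H_0$ is the Hessian of a sum of one-step actions. The action of a free particle is $|x'-x|^2/(2\tau)$. That of a pair with centre of mass $\bar x$ is
\[
|\bar x'-\bar x|^2/\tau+(|y|+|y'|)^2/(4\tau).
\]
Split $\delta y$ into its radial part $\delta r$ and transverse part $\delta y_\perp$. The Hessian of the pair action is at least
\[
\frac2\tau|\delta\bar x'-\delta\bar x|^2+\frac1{2\tau}\Big[(\delta r+\delta r')^2+|\delta y_\perp|^2+|\delta y'_\perp|^2\Big].
\]
The bracket is at least $(|\delta y'|-|\delta y|)^2$, and $|\delta x_1|^2+|\delta x_2|^2=2|\delta\bar x|^2+|\delta y|^2/2$.

Let $\xi_k$ be the part of $\xi$ at time $k\tau$, extended by zero outside the interior nodes. Summing over the particles and pairs of each step, the triangle inequality gives
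\[
\langle\xi,H_0\xi\rangle\ge\frac1\tau\sum_k(|\xi_{k+1}|-|\xi_k|)^2\ge\frac{|\xi|^2}{n^2\tau},
\]
because $\xi_0=0$. Finally $n^2\tau\le\tau^{-3}$.
\end{proof}

For each free particle or pair in a regular step, let $B$ be the derivative of the final positions with respect to the initial velocities. Allow a velocity kick $E$ at each interior node. The map from the inputs and the kicks to all node positions is block triangular in time, with determinant $\prod\det B$. The map from the node positions to the boundary positions and the kicks has determinant $\pm\det H$. Composing the two gives a form of Hill's formula:
\begin{equation}\label{eq:hill}
\Big|\det\frac{\partial(\text{boundary positions})}{\partial(\text{inputs})}\Big|=|\det H|\prod|\det B| .
\end{equation}

\subsection{The perturbed trajectory}\label{s43}
Put $\sigma=\eta^{9/8}$. Take independent standard Gaussian vectors $\xi_{k,i}$ at the interior nodes. Define $Y=X$ at the boundary nodes, and
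\[
Y=X-\sigma H(X)^{-1}\xi
\]
at the interior nodes. Given $X$, each coordinate of $Y-X$ is Gaussian with variance at most $\sigma^2\tau^{-8}$. We may therefore also condition on
\[
|\xi_{k,i}|\le V,\qquad |Y_{k,i}-X_{k,i}|\le\rho:=\sigma V\tau^{-4}\qquad\text{for all nodes},
\]
which fails with probability less than $\eta^{100}$.

Take also independent rotations $R\sim\lambda_0$, one for each regular pair of each step. We define the velocities $W_k$ at the beginning of step $k$, and $W^-_{k+1}$ at its end. Free particles and centres of mass move uniformly from $Y_k$ to $Y_{k+1}$. For a pair with relative positions $y,y'$ in $Y_k,Y_{k+1}$, the relative velocities are
\[
\mathsf w(y,R^{-1}y')\qquad\text{and}\qquad R\,\mathsf w'(y,R^{-1}y').
\]
Thus $(Y_{k+1},W_{k+1}^-)$ is obtained from $(Y_k,W_k)$ by the two-body flow followed by the rotation $R$.

The leading terms in \eqref{eq:pinned} are unchanged by this insertion of $R$. So it modifies the velocities by only $\eta\ell\tau^{-C}$. Taylor's formula gives $E(Y)=\sigma\xi+O(\rho^2\tau^{-C})$ at each node. Consequently
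\begin{equation}\label{eq:kick}
W_{k,i}-W^-_{k,i}=\sigma\big(\xi_{k,i}+O(\eta^{1/8}\tau^{-C})\big)
\end{equation}
at interior nodes. Moreover,
\begin{equation}\label{eq:close}
\text{$(Y,W)$ and $(Y,W^-)$ are within $\sigma\tau^{-C}$ of the true states.}
\end{equation}
This is much less than the margin $\tau\eta$ in the definition of separated particles. Among the regular particles, the free lines issued from $(Y_k,W_k)$ therefore meet exactly in the pairs listed by the pattern.

\subsection{Comparison with a random dynamics}\label{s44}
We define a law $P$ sequentially. Draw the number of particles, their positions and their velocities from the Gibbs measure. Then do the following in each step $k$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Declare each particle absent with probability $\tau^2$, independently.
\item If $k\ge1$, add $\sigma$ times a standard Gaussian to the velocity of each particle present in both steps $k-1$ and $k$. Give each newly present particle a uniform position and a Maxwellian velocity.
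\item Pair the present particles whose free lines meet during the step. If this is not a matching, form no pairs.
\item Apply free flight to the unpaired present particles and the two-body flow to the pairs. Rotate the pairs independently according to $\lambda_0$.
\end{enumerate}
Let $\Xi$ be the list of all variables drawn, with the velocities after the kicks as coordinates. The perturbed trajectory defines such a list: the absent particles are the non-regular ones, and those absent in step $0$ keep their true initial velocities. Let $Q$ be its law.

\begin{lemma}\label{lem:KL}
The relative entropy satisfies $\mathrm{Ent}(Q\,|\,P)\le CV^2K\tau^{5/4}n\bN$.
\end{lemma}

\begin{proof}
First, $\Xi$ determines everything used in its construction. It determines the pattern, $R$, $W$ and $Y$. Through $W$ it determines the local functions $\mathsf w,\mathsf w'$. Two zeros of $E$ within $\rho$ of $Y$, with the same boundary positions, coincide by Lemma \ref{lem:coer}. So $\Xi$ determines $X$, and hence $Z_0$, the perturbed inputs and $\xi$. We can therefore compute the density of $Q$ by a change of variables.

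Let $N_i$ be the number of interior nodes. By \eqref{eq:hill}, the map from the inputs and $\xi$ to $Y$ has Jacobian
\[
|\det H|\prod|\det B|\cdot\frac{\sigma^{3N_i}}{|\det H|}=\sigma^{3N_i}\prod|\det B| .
\]
The nonlocal determinant has cancelled. For fixed $R$, the map from the initial positions of the strands and $W$ to $Y$ has Jacobian $\prod|\det B'|$. Here $B'$ is the matrix $B$ evaluated at $(Y_k,W_k)$. Let $\gamma$ be the standard Gaussian density on $\R^3$. By \eqref{eq:input}, the density of $Q$ with respect to Lebesgue measure and the measures $\lambda_0$ is at most
\[
2\,\mathsf G(Z_0)\,(2\sigma_1)^{-6N_b}\prod_{\text{interior nodes}}\sigma^{-3}\gamma(\xi_{k,i})\ \prod\frac{|\det B'|}{|\det B|}.
\]
The factor $2$ accounts for the conditioning.

We bound the logarithm of its ratio to the density of $P$, term by term.
\begin{itemize}[leftmargin=*]
\item By \eqref{eq:kick}, each interior node contributes at most $\eta^{1/8}\tau^{-C}$.
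\item For free particles $B'=B$. By \eqref{eq:pinned}, each pair contributes at most $\ell\tau^{-C}$.
\item The initial positions are unchanged. By \eqref{eq:close}, each initial velocity contributes at most $\sigma\tau^{-C}$.
\item The choice of the absent particles costs $C\tau^2\bN$ per step, and $CV$ for each absence.
\item Each strand starting at a positive time costs at most $6\log(1/\sigma_1)+CV^2\le CVK/h$.
\end{itemize}
By \eqref{eq:Nb}, the last item has expectation at most $CV^2K\tau^2h^{-1}n\bN$. The others are smaller, and $h=\tau^{3/4}$.
\end{proof}

\subsection{Conclusion}\label{s45}
Let $R_k$ be the family of rotations of step $k$, and $m_k$ their number. Let $\cF_k$ be generated by the coordinates of $\Xi$ drawn before $R_k$. It determines the pattern up to step $k$ and the state just before the rotations of that step. Let $e_k$ be the entropy, relative to $\lambda_0^{\otimes m_k}$, of the law of $R_k$ given $\cF_k$ under $Q$. The chain rule gives $\sum_k\E e_k\le\mathrm{Ent}(Q\,|\,P)$.

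Marton's inequality \cite{Marton} states that a law with entropy $e$ relative to a product of $m$ factors can be coupled with that product so that at most $\sqrt{me/2}$ coordinates differ on average. Apply it given $\cF_k$. We obtain a family $R_k'$, with conditional law $\lambda_0^{\otimes m_k}$, coupled with a first sample of $Q$. Let $\bz$ be the true trajectory of this sample. Let $\cE_k$ consist of the non-regular particles and the pairs on which $R_k'\ne R_k$. Since $\E m_k\le C\tau\bN$, Cauchy--Schwarz and Lemmas \ref{lem:count} and \ref{lem:KL} give
\[
\sum_k\E|\cE_k|\le CV\tau^2n\bN+C\big(\tau n\bN\cdot V^2K\tau^{5/4}n\bN\big)^{1/2}\le e^{CT}\tau^{9/8}n\bN .
\]

Now draw a second sample of $Q$ with the same coordinates in $\cF_k$, conditionally independent of everything else. Let $\bz'$ be its true trajectory and $R_k''$ its rotations in step $k$. Given $\bz'$, the family $R_k''$ has law $\lambda_0^{\otimes m_k}$, by the construction in Subsection \ref{s43}. Given the whole second sample, $R_k'$ has the same law. So the rotations $R_k'(R_k'')^{-1}$ are independent with law $\lambda$ given $\bz'$. Give the isolated pairs that are not regular further independent rotations.

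Property (a) follows from \eqref{eq:close}, since the two samples share $\cF_k$ and the rotations of step $k$ change velocities by at most $CV\ell$.

For (b), let $S$ be the common state of a regular pair just before its rotation. By \eqref{eq:close}, the state of the pair at time $(k+1)\tau$ is within $\sigma\tau^{-C}$ of $R_kS$ in $\bz$, and of $R_k''S$ in $\bz'$. After rotation by $R_k'(R_k'')^{-1}$, the latter is within $C\sigma\tau^{-C}$ of $R_k'S$. Outside $\cE_k$ this equals $R_kS$. The same holds for free particles, without rotation, and $C\sigma\tau^{-C}\le\eta^{11/10}$.

Finally, the conditionings change the laws of $\bz$ and $\bz'$ by at most $C\eta^{100}$ in total variation. We remove them by modifying the coupling on an event of probability at most $\eta^{10}$. \qed

\end{document}
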